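\documentclass[11pt]{article}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Pb{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Var{{\mathrm{Var}}}
\def\Cov{{\mathrm{Cov}}}
\def\dist{{\mathrm{dist}}}
\def\eps{\varepsilon}
\def\Nc{{\mathcal N}}
\def\Pc{{\mathcal P}}
\def\Wc{{\mathcal W}}
\def\Xc{{\mathcal X}}
\def\vt{\vartheta}
\def\hF{\widehat F}

\title{Corrector theory for nonconvex and combinatorial problems in two-dimensional random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fluctuations of quantities, such as minimal energies, that are computed from a two-dimensional random medium, and we ask whether multi-scale algorithms reproduce them. Our structural assumption is that cutting a square out of the domain changes the quantity by an amount of the order of the perimeter. We assume no linearity, no convexity and no uniqueness of solutions.

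For independent media, stationary or not, we prove that the fluctuations agree to leading order with those of a sum of independent cell problems posed on patches of side $\delta$. The variance of the error per unit area is $O(1/\log\log\delta)$, and this rate is optimal. The fluctuations are therefore Gaussian. The corresponding statement is false in every dimension $d\ge3$. We also treat media with long-range correlations, and show that the rules found by Bal and Jing for a one-dimensional linear equation hold throughout this class.

As applications, we obtain central limit theorems in two dimensions for the minimum of nonconvex phase-field energies, for the eigenvalue counting function of random lattice operators at every energy, for the free energy and ground state energy of finite-range spin glasses, and for the lengths of the shortest traveling salesman tour and of the Steiner tree through $n$ random points.
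\end{abstract}

\section{Introduction}
\label{sec:intro}

Many quantities attached to a finely heterogeneous material, such as its minimal energy per unit volume or its density of vibration modes, become deterministic when the sample is large. The leading random term around the mean is called the random corrector, and it measures the uncertainty of any deterministic prediction. A computation on the whole sample is seldom affordable, so one also wants to know which algorithms built from small sub-samples get this term right.

Bal and Jing \cite{BJ} turned the last question into a benchmark, the \emph{corrector test}, and carried it out for the linear elliptic equation in one dimension. Two rules came out of their analysis. With short range correlations (SRC), it is enough to solve independent problems on small patches, provided the patches cover the domain. The heterogeneous multi-scale method (HMM), which samples only part of the domain, amplifies the fluctuations. With long range correlations (LRC), sparse sampling is harmless. They later studied a random potential in two dimensions \cite{BJ2}. They expected their rules to extend to nonlinear and non-elliptic problems, and to situations in which no theory of fluctuations exists. We confirm this expectation for a large class of two-dimensional problems, and in doing so we supply the missing theory.

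For linear equations in divergence form, fluctuations are now understood in every dimension \cite{AKM,DFG,DGO,GM}. The proofs show that a local change of the medium has an essentially local effect on the solution. The general central limit theorems of geometric probability rest on a property of the same kind, called stabilization \cite{C08,KL,PY}. Such information is not available for frustrated problems. Consider for instance
\begin{equation}
\label{eq:model}
\min_u\int_{(0,1)^2}\eps^2a\Big(\frac x\eps,\omega\Big)|\nabla u|^2+P\Big(\frac x\eps,u,\omega\Big)\,dx,
\end{equation}
where $u$ is vector valued and $P$ is not convex in $u$. As far as one knows, changing $P$ in one cell could rearrange the minimizer throughout the domain.

Three classical problems present the same obstacle. For short-range spin glasses, the variance of the free energy is of the order of the volume \cite{WA}, but the known central limit theorem \cite{C19} for the random field Ising model uses monotonicity. For eigenvalue statistics of random operators, Gaussian limits are known in one dimension \cite{KP}, and in higher dimensions for smooth test functions \cite{Dolai}. For the length $T_n$ of the shortest tour through $n$ uniform points of the unit square, $T_n/\sqrt n$ converges \cite{BHH}, and $T_n-\E T_n$ is exactly of order one with sub-Gaussian tails \cite{Rhee,RT}. Its asymptotic normality is a long-standing question; see \cite{Steele,Yukich} for background.

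These problems share one elementary property. Measure lengths in units of $\eps$, so that the domain is a square of side $L=1/\eps$, and let $F_L$ be the quantity of interest. If a square $B$ of side $r$ is cut out, and the problem is solved separately inside and outside, then
\begin{equation}
\label{eq:cut}
|F_L-F_B-F_{\rm outside}|\lesssim r.
\end{equation}
This is the usual route to a law of large numbers. It looks too crude for the fluctuations, which are of order $L$. Indeed, let $F^\delta_L$ be the sum of the $F_B$ over a grid of patches of side $\delta$. Then \eqref{eq:cut} bounds $F_L-F_L^\delta$ only by $L^2/\delta$. Our main estimate says that this large error is almost deterministic:
\begin{equation}
\label{eq:intro}
\Var(F_L-F_L^\delta)\le CL^2\Big(\frac1{\log\log\delta}+\frac\delta L\Big),\qquad 3\le\delta\le L.
\end{equation}
The corrector test asks whether the following diagram commutes:
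\begin{equation}
\label{eq:cd}
\begin{CD}
{\displaystyle\frac{F^\delta_L-\E F^\delta_L}{L}} @>{\delta\uparrow L}>(i)> {\displaystyle\frac{F_L-\E F_L}{L}}\\
@V{L\to\infty}V(ii)V @V(iii)V{L\to\infty}V\\
\Nc(0,\sigma_\delta^2) @>{\delta\to\infty}>(iv)> \Nc(0,\sigma^2).
\end{CD}
\end{equation}
In \cite{BJ}, path (iii) is known beforehand and serves as the reference. Here it is a conclusion. Path (ii) is the classical central limit theorem, and \eqref{eq:intro} makes (i) uniform in $L$, so (iii) and (iv) follow. In this way we obtain Gaussian limits for \eqref{eq:model} and for the three problems above, in two dimensions. We know of no earlier proof of these limits.

The mechanism behind \eqref{eq:intro} comes from statistical physics. In the plane, the perimeter of a square is comparable to the square root of its area, as Imry and Ma observed \cite{IM}. Aizenman and Wehr \cite{AW} exploited this borderline case by noting that a nondegenerate Gaussian variable cannot be bounded. They deduced that disorder rounds first-order phase transitions in two dimensions. Related variance bounds appear in \cite{ANSW}, and quantitative versions with doubly logarithmic rates in \cite{C18,DHP}. Those works concern the influence of boundary conditions on Gibbs states. We apply the same idea to the whole variance of an arbitrary function. The additional ingredient is that the Efron--Stein bound \cite{ES} decreases when the blocks are enlarged, and so must be nearly constant across some range of scales. On that range the function is close to a sum of independent terms, whatever the underlying problem may be.

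Section \ref{sec:main} contains the hypotheses and the main theorems. The basic variance estimate is proved in section \ref{sec:var}, and the limit theorems are deduced from it in section \ref{sec:conv}. Sections \ref{sec:appl} and \ref{sec:tsp} are devoted to the applications. In section \ref{sec:sharp}, we show that neither the rate nor the restriction on the dimension can be improved. Section \ref{sec:concl} discusses what remains open, and the appendix contains a lemma on sums of symmetric variables.

\section{Main results on fluctuations and the corrector test}
\label{sec:main}

A \emph{square of side $r$} is a translate of $V_r=\{0,\dots,r-1\}^2$ in $\Z^2$. In continuous problems, the site $z$ stands for the cell $z+[0,1)^2$. We write $\hF=F-\E F$ and
\[
\vt(r)=\frac1{\log\log(16r)}.
\]
We denote by $\Wc$ the quadratic Wasserstein distance between laws. Convergence in $\Wc$ is convergence in distribution together with convergence of second moments. The letter $C$ stands for a constant that may change at each occurrence. It is numerical in Theorems \ref{thm:main} and \ref{thm:src} and in their proofs.

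\subsection{Models for the medium}

The medium is a family $\omega=(\omega_z)_{z\in\Z^2}$ of random elements of a measurable space, and $\omega_A$ is its restriction to $A$. For instance, $\omega_z$ may describe the coefficients in the cell $z$, or the points of a Poisson process in that cell. Our SRC assumptions are the following.
\begin{enumerate}
\item[(S1)] The $\omega_z$ are independent.
\item[(S2)] The $\omega_z$ are identically distributed.
\end{enumerate}
The main estimate uses (S1) only. Under (S1), let $\omega'$ be an independent copy of $\omega$, let $\omega^A$ be equal to $\omega'$ on $A$ and to $\omega$ elsewhere, and set
\[
D_AG=G(\omega)-G(\omega^A).
\]
For LRC we use a Gaussian model, as in \cite{BJ}, with an additional white component.
\begin{enumerate}
\item[(L1)] $\omega_z=g_z+\eta_z$, where the $\eta_z$ are independent standard normal variables, and $g$ is a centered stationary Gaussian field independent of $\eta$. The covariance of $g$ satisfies $R(z)\sim\kappa|z|^{-\alpha}$ as $|z|\to\infty$, with $\kappa>0$ and $0<\alpha<2$.
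\end{enumerate}

\subsection{Cell problems and multi-scale algorithms}

For each square $B$ we are given a square integrable function $F_B$ of $\omega_B$, the value of the \emph{cell problem} on $B$. The quantity to be computed is a square integrable function $F$ of $\omega_V$, where $V\subset\Z^2$ is finite. The following conditions involve a constant $K>0$.
\begin{enumerate}
\item[(N1)] For all squares $B\subset A$, with $B$ of side $r$, there is a function $\rho\ge0$ of $\omega_{A\setminus B}$ with $\E\rho^2\le K^2r$, such that an arbitrary change of $\omega_B$ changes $F_A-F_B$ by at most $Kr+\rho$. Moreover, $\Var\,F_{\{z\}}\le K^2$ for all $z$.
\item[(N2)] For every square $B\subset V$ of side $r$,
\[
\E\big(|D_B(F-F_B)|-Kr\big)_+^2\le K^2r.
\]
\item[(N3)] $F_{B+x}(\omega)=F_B(\omega_{\cdot+x})$ for all $B$ and all $x\in\Z^2$.
\end{enumerate}
Condition (N1) is what an inequality like \eqref{eq:cut} provides. If $V$ is a square, it implies (N2) for $F=F_V$. Condition (N2) leaves room for other domains and other boundary conditions. Condition (N3) is needed only in the stationary theorems. For LRC we use deterministic versions of (N1) and (N2).
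\begin{enumerate}
\item[(L2)] For $A,B,r$ as in (N1) and (N2), an arbitrary change of $\omega_B$ changes $F_A-F_B$ and $F-F_B$ by at most $Kr$. The oscillation of $F_{\{z\}}$ is at most $K$.
\end{enumerate}

When $V=V_L$ we write $F_L$ for $F$. Let $\Pc_h$ be the family of the $\lfloor L/h\rfloor^2$ squares $x+V_h$, $x\in h\Z^2$, that lie in $V_L$. For $Q=x+V_h$ and $\delta\le h$, put $Q^\delta=x+V_\delta$. We consider the schemes
\begin{equation}
\label{eq:schemes}
F_L^\delta=\sum_{B\in\Pc_\delta}F_B,\qquad F_L^{h,\delta}=\Big(\frac h\delta\Big)^2\sum_{Q\in\Pc_h}F_{Q^\delta}.
\end{equation}
The first is the analogue of the hybrid scheme of \cite[\S7]{BJ}. The second is the analogue of HMM with mesh size $h$ and patch size $\delta$.

\subsection{Three families of problems}
\label{sec:examples}

{\em (a) Nonconvex energies.} Fix $m\ge1$ and $M,\lambda,\Lambda>0$. Let $W(x,u,\xi;w)$ be measurable, continuous in $(u,\xi)$, and such that $\lambda|\xi|^2-\Lambda\le W\le\Lambda(1+|\xi|^2)$ for $|u|\le M$. Set
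\[
F_A=\inf\Big\{\int_AW(x,u,\nabla u;\omega_{\lfloor x\rfloor})\,dx\ :\ u\in H^1(A;\R^m),\ |u|\le M\Big\}.
\]
After a change of scale, this includes \eqref{eq:model} with the constraint $|u|\le M$.

\medskip
{\em (b) Eigenvalue counts.} Let the real numbers $q_z$, $a_{z,z+e_1}$ and $a_{z,z+e_2}$ be functions of $\omega_z$, and fix $E\in\R$. Let $F_A$ be the number of eigenvalues smaller than $E$ of the operator $-\nabla\cdot a\nabla+q$ on $\ell^2(A)$, defined by the quadratic form
\[
\sum_{\text{edges }\{z,y\}\subset A}a_{z,y}(u_z-u_y)^2+\sum_{z\in A}q_zu_z^2.
\]
The case $a\equiv1$ is the Anderson model.

\medskip
{\em (c) Spin systems.} The spins $s_z$ take values in a compact metric space with a probability measure $\nu$. Let $H_z(s;\omega_z)$ be a continuous function of the spins in $z+[-r_0,r_0]^2$. Put $m_z=\sup_s|H_z|$, and assume $\sup_z\E m_z^2<\infty$. Set
\[
F_A=-\frac1\beta\log\int\exp\Big(-\beta\sum_{z\in A}H_z\Big)\prod_y\nu(ds_y)\quad\text{for }0<\beta<\infty,
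\]
and $F_A=\min_s\sum_{z\in A}H_z$ for $\beta=\infty$. The Edwards--Anderson spin glass has uniform spins $s_z=\pm1$ and $H_z=-\sum_{i=1,2}J_{z,i}s_zs_{z+e_i}$, with independent couplings $J_{z,i}$.

\medskip
In each case, (N3) holds if the local rule is the same in every cell.

\subsection{Main theorems}

The first theorem requires no stationarity.

\begin{theorem}
\label{thm:main}
Assume {\upshape (S1)}, {\upshape (N1)} and {\upshape (N2)}.

{\upshape (i)} Let $\Pc$ be a family of disjoint squares of side $\delta$ contained in $V$, and let $n_0$ be the number of sites of $V$ that they do not cover. Then
\begin{equation}
\label{eq:main}
\Var\Big(F-\sum_{B\in\Pc}F_B\Big)\le CK^2\big(\vt(\delta)|V|+n_0\big).
\end{equation}

In the next two items, $V=V_L$ and $L\to\infty$. The medium and the cell problems may depend on $L$, but $K$ may not.

{\upshape (ii)} Suppose that for each fixed $\delta$ the variables $\hF_B^2$, for $B\in\Pc_\delta$ and $L\ge1$, are uniformly integrable. Then
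\[
\Wc\big(L^{-1}\hF_L,\ \Nc(0,L^{-2}\Var\,F_L)\big)\longrightarrow0.
\]

{\upshape (iii)} Let $Y_L$ be the output of an algorithm, possibly adaptive and randomized, that reads at most $n_L=o(L^2)$ of the variables $\omega_z$. Then $\Var\,\E[F_L\,|\,Y_L]=o(L^2)$.
\end{theorem}

Item (i) compares the scheme and the exact problem on the same realization, which is stronger than comparing their laws. Item (iii) says that no algorithm can do so from a vanishing fraction of the medium when the variance is of order $L^2$. The hypotheses (N1)--(N3) are stable under linear combinations, so finitely many quantities of this type are asymptotically jointly Gaussian.

The second theorem says that the diagram \eqref{eq:cd} commutes in stationary media.

\begin{theorem}
\label{thm:src}
Assume {\upshape (S1)-(S2)} and {\upshape (N1)-(N3)}, and set $\sigma_\delta^2=\delta^{-2}\Var\,F_{V_\delta}$.

{\upshape (i)} There is $\sigma\ge0$ such that $|\sigma_\delta-\sigma|\le CK\vt(\delta)^{1/2}$ for all $\delta$, and
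\[
L^{-1}\hF_L\xrightarrow[L\to\infty]{\Wc}\Nc(0,\sigma^2).
\]

{\upshape (ii)} We have $\sigma=0$ if and only if the essential oscillation of $F_{V_r}$ is at most $K'r$ for some $K'<\infty$ and all $r$.

{\upshape (iii)} For fixed $\delta\le h$, the variable $L^{-1}(F_L^{h,\delta}-\E F_L^{h,\delta})$ converges in $\Wc$ to $\Nc\big(0,(h/\delta)^2\sigma_\delta^2\big)$.
\end{theorem}

Thus HMM multiplies the fluctuations by $h/\delta$. This effect disappears with LRC.

\begin{theorem}
\label{thm:lrc}
Assume {\upshape (L1)-(L2)} and {\upshape (N3)}.

{\upshape (i)} There is $c\in\R$ such that $\Var\big(F_L-c\sum_{z\in V_L}\omega_z\big)=o(L^{4-\alpha})$. Consequently,
\[
\frac{\hF_L}{L^{2-\alpha/2}}\xrightarrow[L\to\infty]{\Wc}\Nc\Big(0,\ c^2\kappa\int_{[0,1]^2}\int_{[0,1]^2}\frac{dx\,dy}{|x-y|^\alpha}\Big).
\]

{\upshape (ii)} For fixed $\delta\le h$,
\[
\limsup_{L\to\infty}L^{\alpha-4}\,\Var(F_L-F_L^{h,\delta})\le C(\kappa,\alpha)K^2\vt(\delta).
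\]
\end{theorem}

The last bound does not depend on $h$, so the sampled fraction of the domain may be arbitrarily small. The constant $c$ can vanish, for instance by symmetry. In that case the theorem gives only upper bounds.

We now turn to the applications.

\begin{theorem}
\label{thm:models}
Under {\upshape (S1)}, the families {\upshape (a)}, {\upshape (b)} and {\upshape (c)} satisfy {\upshape (N1)}. Hence, if {\upshape (S2)} and {\upshape (N3)} also hold, $L^{-1}\hF_{V_L}$ converges in $\Wc$ to $\Nc(0,\sigma^2)$. Moreover:

{\upshape (i)} The families {\upshape (a)} and {\upshape (b)} satisfy {\upshape (L2)} with $F=F_{V_L}$.

{\upshape (ii)} For the Anderson model with non-constant i.i.d.\ potential, $\sigma>0$ at every energy $E$ with $\operatorname{ess\,inf}q_0<E<\operatorname{ess\,sup}q_0+8$.

{\upshape (iii)} In {\upshape (c)}, the same limit holds with periodic or deterministic fixed boundary conditions. For the Edwards--Anderson model with Gaussian couplings, $\sigma>0$ for every $\beta\in(0,\infty]$.
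\end{theorem}

No information on localization or on the number of ground states enters the proof.

For a finite set $\Xc\subset\R^2$, let $T(\Xc)$ be either the length of the shortest closed tour through $\Xc$, or the length of the shortest connected set containing $\Xc$, which is the Steiner tree. We set $T(\emptyset)=0$.

\begin{theorem}
\label{thm:tsp}
Let $X_1,X_2,\dots$ be independent points of $[0,1]^2$ with a common continuous positive density $f$, and let $T_n=T(\{X_1,\dots,X_n\})$. Then
\[
T_n-\E T_n\xrightarrow[n\to\infty]{\Wc}\Nc(0,\tau_f^2),\qquad\tau_f^2=\sigma^2-\frac{\mu^2}4\Big(\int_{[0,1]^2}\sqrt f\Big)^2>0.
\]
The constants $\sigma$ and $\mu$ do not depend on $f$, and $\mu$ is the limit of $\E T_n/\sqrt n$ for uniform points.
\end{theorem}

For tours, $\mu$ is the constant of Beardwood, Halton and Hammersley \cite{BHH}, and the scheme $F^\delta_L$ is the sum of the lengths of the subtours in a dissection algorithm of the type introduced by Karp \cite{Karp}.

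\section{The variance of a boundary effect}
\label{sec:var}

In this section we assume (S1), and $G$ is a square integrable function of $\omega_V$.

\subsection{The orthogonal decomposition}

We use the Hoeffding decomposition \cite{ES}. It writes $G=\sum_{I\subset V}G_I$, where the terms are orthogonal and $\E[G\,|\,\omega_A]=\sum_{I\subset A}G_I$ for every $A\subset V$. The part of the variance that involves $A$ is
\begin{equation}
\label{eq:vdef}
v_A(G):=\frac12\E(D_AG)^2=\E\,\Var(G\,|\,\omega_{V\setminus A})=\sum_{I\cap A\ne\emptyset}\E G_I^2.
\end{equation}
The last expression gives the Efron--Stein inequality in the form
\begin{equation}
\label{eq:ES}
v_V(G)=\Var\,G,\qquad v_{A\cup A'}(G)\le v_A(G)+v_{A'}(G).
\end{equation}
The following estimate is the heart of the paper.

\begin{proposition}
\label{prop:core}
Let $Q\subset V$ be a square of side $\ell$. Suppose that for every $r\le\ell$ and every square $B\subset Q$ of side $r$,
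\begin{equation}
\label{eq:hyp}
\E\big(|D_BG|-Kr\big)_+^2\le K^2r.
\end{equation}
Then $v_Q(G)\le CK^2\ell^2\vt(\ell)$.
\end{proposition}

Used at any single scale, \eqref{eq:hyp} gives only $v_Q(G)\le CK^2\ell^2$. The gain comes from comparing scales.

\subsection{Comparison of two scales}

We abbreviate $v_A=v_A(G)$.

\begin{lemma}
\label{lem:step}
Assume \eqref{eq:hyp}. Let $A\subset Q$ be a square of side $kr$, divided into $k^2$ squares $B$ of side $r$, and let $\gamma_A=\sum_Bv_B-v_A$. Then
\begin{equation}
\label{eq:step}
v_A\le51K^2kr^2+300\cdot11^k\big(\gamma_A+K^2k^2r\big).
\end{equation}
\end{lemma}

\begin{proof}
{\em Approximation by a sum of independent terms.} For each of the squares $B$, set
\[
g_B=\E[G\,|\,\omega_{V\setminus A},\omega_B]-\E[G\,|\,\omega_{V\setminus A}]=\sum_{\emptyset\ne I\cap A\subset B}G_I.
\]
Let $G'$ be the sum of the $G_I$ over the sets $I$ that meet at least two of these squares. Then $G=\E[G\,|\,\omega_{V\setminus A}]+\sum_Bg_B+G'$, and therefore
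\[
D_AG=\sum_BY_B+U,\qquad Y_B=D_Bg_B,\quad U=D_AG'.
\]
By \eqref{eq:vdef}, a set $I$ that meets exactly $j\ge1$ of the squares contributes $(j-1)\E G_I^2$ to $\gamma_A$. Hence
\begin{equation}
\label{eq:U}
\E U^2=2\,\E(G')^2\le2\gamma_A.
\end{equation}
Given $\omega_{V\setminus A}$, the variable $Y_B$ is an antisymmetric function of $(\omega_B,\omega_B')$. The $Y_B$ are thus conditionally independent and symmetric.

{\em Truncation.} We have $Y_B=\E[D_BG\,|\,\omega_{V\setminus A},\omega_B,\omega'_B]$. The function $y\mapsto(|y|-Kr)_+^2$ is convex, so \eqref{eq:hyp} and Jensen's inequality give $\E(|Y_B|-Kr)_+^2\le K^2r$. Let $Z_B$ be the point of $[-Kr,Kr]$ closest to $Y_B$, and put
\[
S=\sum_BZ_B,\qquad S'=\sum_B(Y_B-Z_B).
\]
In each sum, the terms are conditionally independent and symmetric. In particular,
\begin{equation}
\label{eq:Sprime}
\E(S')^2=\sum_B\E(|Y_B|-Kr)_+^2\le K^2k^2r.
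\end{equation}

{\em The sum is almost bounded.} Since $S=D_AG-S'-U$, the hypothesis \eqref{eq:hyp} for the square $A$, together with \eqref{eq:U} and \eqref{eq:Sprime}, yields
\[
\E(|S|-Kkr)_+^2\le3\big(K^2kr+K^2k^2r+2\gamma_A\big)\le6\big(\gamma_A+K^2k^2r\big).
\]
We apply Lemma \ref{lem:sym} conditionally on $\omega_{V\setminus A}$, with $b=Kr$, $M=Kkr$ and $n=k$, and take expectations. This gives
\[
\E S^2\le34K^2kr^2+192\cdot11^k\big(\gamma_A+K^2k^2r\big).
\]
Finally, $2v_A=\E(S+S'+U)^2\le3\big(\E S^2+K^2k^2r+2\gamma_A\big)$, and \eqref{eq:step} follows.
\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Suppose first that $\ell=2^m$. For $0\le j\le m$, divide $Q$ into squares $B$ of side $2^j$, and set
\[
u_j=\frac1{K^2\ell^2}\sum_Bv_B.
\]
By \eqref{eq:ES}, the sequence $u_j$ is nonincreasing. By \eqref{eq:hyp} with $r=1$, we have $v_{\{z\}}\le2K^2$, so $u_0\le2$. We must show that $u_m\le C\vt(2^m)$, and we may assume $m\ge11^4$.

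Let $k=2^s$ be the largest power of two with $11^k\le\sqrt m$. Then $k\ge C^{-1}\log m$ and $1\le s\le\log m\le m/2$. Take $r=2^j$ in \eqref{eq:step}, and sum over the squares $A$ of side $2^{j+s}$. We obtain
\[
u_m\le u_{j+s}\le\frac{51}k+300\sqrt m\,\big(u_j-u_{j+s}+2^{-j}\big),\qquad0\le j\le m-s.
\]
The sum over $j$ of the last parenthesis is at most $su_0+2\le2s+2$. Averaging over $j$, we find
\[
u_m\le\frac{51}k+\frac{300\sqrt m\,(2s+2)}{m-s+1}\le\frac C{\log m},
\]
as required.

For general $\ell$, choose a power of two $\ell_0\in(\sqrt\ell/2,\sqrt\ell]$. Divide $Q$ into squares of side $\ell_0$ and at most $2\ell^{3/2}$ single sites. By \eqref{eq:ES} and the first case,
\[
v_Q\le CK^2\ell^2\vt(\ell_0)+4K^2\ell^{3/2}\le CK^2\ell^2\vt(\ell).\qedhere
\]
\end{proof}

\section{Convergence of the corrector as $L\to\infty$}
\label{sec:conv}

We apply Proposition \ref{prop:core} to the difference between the exact problem and a cell problem.

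\begin{lemma}
\label{lem:local}
Assume {\upshape (S1)}, {\upshape (N1)} and {\upshape (N2)}. For every square $Q\subset V$ of side $\ell$ and every $z\in V$,
\[
v_Q(F-F_Q)\le CK^2\ell^2\vt(\ell),\qquad v_{\{z\}}(F)\le CK^2,\qquad\Var\,F_Q\le CK^2\ell^2.
\]
\end{lemma}

\begin{proof}
For a square $B\subset Q$ of side $r$, write $F-F_Q=(F-F_B)-(F_Q-F_B)$. By (N1),
\[
\big(|D_B(F-F_Q)|-2Kr\big)_+\le\big(|D_B(F-F_B)|-Kr\big)_++\rho.
\]
So $G=F-F_Q$ satisfies \eqref{eq:hyp} with $2K$ in place of $K$, which gives the first bound. The second follows from $v_{\{z\}}(F)\le2v_{\{z\}}(F-F_{\{z\}})+2\Var\,F_{\{z\}}$. The third follows from the second, applied to $F_Q$, and from \eqref{eq:ES}.
\end{proof}

\subsection{Short range media}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\em The error of the scheme.} Let $G=F-\sum_{B\in\Pc}F_B$. For $B\in\Pc$ we have $v_B(G)=v_B(F-F_B)$, because the other cell problems do not involve $\omega_B$. For an uncovered site $z$ we have $v_{\{z\}}(G)=v_{\{z\}}(F)$. Now \eqref{eq:main} follows from \eqref{eq:ES} and Lemma \ref{lem:local}.

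{\em Asymptotic normality.} Put $\xi_L=L^{-1}\hF_L$ and $\xi_L^\delta=L^{-1}\sum_{B\in\Pc_\delta}\hF_B$. The family $\Pc_\delta$ leaves at most $2\delta L$ sites uncovered, so
\begin{equation}
\label{eq:xi}
\|\xi_L-\xi_L^\delta\|_{2}\le CK\big(\vt(\delta)+\delta/L\big)^{1/2}.
\end{equation}
Fix $\delta$. The terms of $\xi_L^\delta$ are independent, their total variance is bounded, and uniform integrability gives Lindeberg's condition. Along any subsequence on which $\Var\,\xi_L^\delta$ converges, $\xi_L^\delta$ therefore converges in $\Wc$ to a Gaussian. Hence $\Wc\big(\xi_L^\delta,\Nc(0,\Var\,\xi^\delta_L)\big)\to0$. By the triangle inequality and \eqref{eq:xi},
\[
\limsup_{L\to\infty}\Wc\big(\xi_L,\Nc(0,\Var\,\xi_L)\big)\le CK\vt(\delta)^{1/2}.
\]
Letting $\delta\to\infty$ proves (ii).

{\em Algorithms that read little.} Fix $\delta$. We reveal to the algorithm all uncovered sites, and also the whole square of $\Pc_\delta$ whenever it reads one of the sites of that square. Let $\mathcal G$ be generated by the revealed information and by the internal randomness of the algorithm. At each stage, the unopened squares are conditionally independent and have their original laws. Thus $\E[\xi_L^\delta\,|\,\mathcal G]$ is the sum of $L^{-1}\hF_B$ over the opened squares. Taken in the order of opening, these terms are at most $n_L$ martingale increments, each with conditional variance at most $CK^2\delta^2/L^2$. Since $Y_L$ is $\mathcal G$-measurable,
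\[
\big\|\E[\xi_L\,|\,Y_L]\big\|_2\le\|\xi_L-\xi_L^\delta\|_2+CK\delta\sqrt{n_L}/L.
\]
We let $L\to\infty$ and then $\delta\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:src}]
{\em Convergence.} The $F_B$, $B\in\Pc_\delta$, are now identically distributed. Item (iii) is the classical central limit theorem. Moreover $\|\xi_L^\delta\|_2\to\sigma_\delta$, so \eqref{eq:xi} gives
\[
\limsup_{L\to\infty}\big|\|\xi_L\|_2-\sigma_\delta\big|\le CK\vt(\delta)^{1/2}.
\]
For $F_L=F_{V_L}$ we have $\|\xi_L\|_2=\sigma_L$. Hence $\sigma_L$ is a Cauchy sequence, and its limit $\sigma$ satisfies the stated bound. For general $F_L$, the same inequality shows that $\|\xi_L\|_2\to\sigma$. Item (i) then follows from Theorem \ref{thm:main}(ii).

{\em Degeneracy.} Suppose that $\sigma=0$, and fix $r$. By orthogonality,
\[
\sum_{B\in\Pc_r}\Var\,\E[F_{V_L}\,|\,\omega_B]\le\Var\,F_{V_L}=o(L^2).
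\]
We can therefore choose $B=B(L)\in\Pc_r$ so that $p_B:=\E[F_{V_L}\,|\,\omega_B]$ has variance tending to zero. Averaging (N1) over $\omega_{V_L\setminus B}$, we get $|D_B(p_B-F_B)|\le Kr+\E\rho\le2Kr$. Consequently $(|D_BF_B|-2Kr)_+\le|D_Bp_B|$, which tends to zero in $L^2$. The law of the left side does not depend on $L$, so the left side vanishes almost surely. The essential oscillation of $F_{V_r}$ is thus at most $2Kr$.

Conversely, suppose this oscillation is at most $K'r$ for all $r$. By (N1), $G=F_{V_L}$ satisfies \eqref{eq:hyp} with constant $K+K'$. Proposition \ref{prop:core} gives $\sigma=0$.
\end{proof}

\subsection{Long range media}

Conditionally on $g$, the medium (L1) is independent but not stationary. By (L2), Lemma \ref{lem:local} applies to the conditional law, with constants that do not depend on $g$.

\begin{proof}[Proof of Theorem \ref{thm:lrc}]
{\em The constant $c$.} Write $\bar\eta_Q=\sum_{z\in Q}\eta_z$. This variable is centered, and independent of $g$ and of the $\eta_z$ with $z\notin Q$. If $Q\subset V$ has side $\ell$, Cauchy--Schwarz and Lemma \ref{lem:local} give
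\begin{equation}
\label{eq:resp}
\big|\E[(F-F_Q)\bar\eta_Q\,|\,g]\big|\le CK\ell^2\vt(\ell)^{1/2}.
\end{equation}
Also $|\E[F\eta_z\,|\,g]|\le2K$, because a change of $\omega_z$ changes $F$ by at most $2K$. Define $c_\ell=\ell^{-2}\E[F_{V_\ell}\bar\eta_{V_\ell}]$, so that $|c_\ell|\le2K$. Apply these bounds to $F=F_{V_h}$, with $V_h$ divided into squares of side $\ell$ and at most $2\ell h$ single sites. We get $|c_h-c_\ell|\le CK(\vt(\ell)^{1/2}+\ell/h)$. Hence $c_\ell$ has a limit $c$, and
\begin{equation}
\label{eq:c}
|c_\ell-c|\le CK\vt(\ell)^{1/2}.
\end{equation}

{\em A common estimate.} Fix $\delta\le h$, and let $G=F_L-\sum_{Q\in\Pc_h}H_Q$, where either
\[
H_Q=(h/\delta)^2F_{Q^\delta}\quad\text{for all }Q,\qquad\text{or}\qquad H_Q=c\sum_{z\in Q}\omega_z\quad\text{for all }Q.
\]
The number $h^{-2}\E[H_Q\bar\eta_Q]$ equals $c_\delta$ in the first case and $c$ in the second. We claim that in both cases
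\begin{equation}
\label{eq:claim}
\limsup_{L\to\infty}L^{\alpha-4}\,\Var\,G\le C(\kappa,\alpha)K^2\vt(\delta).
\end{equation}
The first case is item (ii). In the second case, $\sum_QH_Q$ differs from $c\sum_{z\in V_L}\omega_z$ by a sum over $O(L)$ sites, whose variance is $O(L^{3-\alpha})$. Taking $\delta=h\to\infty$ then gives the first assertion of (i). The limit law follows, since $\sum_{z\in V_L}\omega_z$ is Gaussian with variance $L^2+\sum_{z,y\in V_L}R(z-y)$.

{\em Proof of \eqref{eq:claim}.} By \eqref{eq:ES}, $\E\,\Var(G\,|\,g)=O(L^2)=o(L^{4-\alpha})$. The function $\Phi(g)=\E[G\,|\,g]$ is smooth, and its partial derivatives $\phi_z=\E[G\eta_z\,|\,g]$ are bounded uniformly in $z$, $g$ and $L$. The Gaussian Poincar\'e inequality gives
\[
\Var\,\Phi\le\E\sum_{z,y\in V_L}R(z-y)\phi_z\phi_y.
\]
The terms involving a site not covered by $\Pc_h$ contribute $O(L^{3-\alpha})$. Let $x_Q$ be the lower left corner of $Q$. For $z\in Q$ and $y\in Q'$, we have $R(z-y)-R(x_Q-x_{Q'})=o(|z-y|^{-\alpha})$ as $|z-y|\to\infty$. Therefore
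\begin{equation}
\label{eq:form}
\Var\,\Phi\le\E\sum_{Q,Q'\in\Pc_h}R(x_Q-x_{Q'})\phi_Q\phi_{Q'}+o(L^{4-\alpha}),
\end{equation}
where
\[
\phi_Q=\sum_{z\in Q}\phi_z=\E[(F_L-F_Q)\bar\eta_Q\,|\,g]+\E[(F_Q-H_Q)\bar\eta_Q\,|\,g].
\]
Let $\psi_Q$ be the last term minus its expectation, and let $e_Q=\phi_Q-\psi_Q$. By \eqref{eq:resp} and \eqref{eq:c}, $|e_Q|\le CKh^2\vt(\delta)^{1/2}$.

The quadratic form in \eqref{eq:form} is nonnegative, so its value at $\phi$ is at most twice the sum of its values at $e$ and at $\psi$. The value at $e$ is at most $(C(\kappa,\alpha)+o(1))K^2\vt(\delta)L^{4-\alpha}$. The variable $\psi_Q$ is a fixed bounded, continuous and centered function of $(g_z)_{z\in Q}$. Since $g$ is Gaussian and $R$ vanishes at infinity, $\E\psi_Q\psi_{Q'}\to0$ as $|x_Q-x_{Q'}|\to\infty$. The expected value of the form at $\psi$ is thus $o(L^{4-\alpha})$. This proves \eqref{eq:claim}.
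\end{proof}

\section{Applications to nonconvex energies, random operators and spin glasses}
\label{sec:appl}

In this section we prove Theorem \ref{thm:models}. Throughout, $B\subset A$ are squares and $B$ has side $r$. Constants may depend on the parameters of the model.

\subsection{Nonconvex energies}

We first show that near-minimizers have bounded energy in each cell. Let $U$ be the interior of a finite union of cells, and let $u$ be a competitor on $U$ with energy at most $F_U+1$. Fix $x\in\R^2$, and let $e(t)$ be the integral of $|\nabla u|^2$ over $U\cap\{|y-x|<t\}$. For $1\le s<t\le2$, take $\chi:\R^2\to[0,1]$ equal to $0$ for $|y-x|\le s$ and to $1$ for $|y-x|\ge t$, with $|\nabla\chi|\le(t-s)^{-1}$. Comparing $u$ with the competitor $\chi u$, we obtain
\[
\lambda e(s)\le2\Lambda\big(e(t)-e(s)\big)+C(t-s)^{-2}.
\]
Hence $e(s)\le\theta e(t)+C(t-s)^{-2}$, with $\theta=2\Lambda/(\lambda+2\Lambda)<1$. We iterate this along the radii $2-\tau^i$, $i\ge0$, where $\sqrt\theta<\tau<1$. The resulting geometric series converges, and we get $e(1)\le C$.

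Now take such near-minimizers $u_1$ on $B$ and $u_2$ on $A\setminus B$, and let $\zeta=\min\{1,\dist(\cdot,\partial B)\}$. The function equal to $\zeta u_1$ on $B$ and to $\zeta u_2$ on $A\setminus B$ is a competitor on $A$. The region where $\zeta<1$ is covered by $Cr$ unit discs, so the local bound shows that its energy is at most $F_B+F_{A\setminus B}+Cr$. In the other direction, a competitor on $A$ can be restricted to the two pieces. Therefore
\[
0\le F_A-F_B-F_{A\setminus B}\le Cr.
\]
The term $F_{A\setminus B}$ does not depend on $\omega_B$, and $|F_{\{z\}}|\le\Lambda$. This proves (N1) with $\rho=0$, and (L2).

\medskip
This also gives some information on the minimizers themselves. Add to $W$ a load $-t\varphi(x/L)\cdot u$, with $\varphi$ bounded, and suppose that minimizers $u_t$ on $V_L$ exist. The minimum $F_L(t)$ is concave and Lipschitz in $t$, and its derivative is $-\int\varphi(x/L)\cdot u_t\,dx$ for almost every $t$. Thus
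\[
\int_{t_1}^{t_2}\int_{V_L}\varphi(x/L)\cdot u_t(x)\,dx\,dt=F_L(t_1)-F_L(t_2).
\]
Theorem \ref{thm:main} therefore applies to linear observables of the solution, after averaging over any fixed interval of loads.

\subsection{Eigenvalue counts}

At most $4r$ edges join $B$ to $A\setminus B$. Deleting them is a perturbation of rank at most $4r$, and it turns the operator into a direct sum. By the min-max principle,
\[
|F_A-F_B-F_{A\setminus B}|\le4r.
\]
Since $F_{\{z\}}\in\{0,1\}$, both (N1) and (L2) hold with $K=8$.

For the Anderson model, let $N_0$ be the limiting distribution function of the eigenvalues of the lattice Laplacian. It is continuous, and strictly increasing on $[0,8]$. By the assumption on $E$, there are $w<w'$ in the support of $q_0$ with $w<E$ and $w'>E-8$. Then $N_0(E-w-t)>N_0(E-w'+t)$ for some small $t>0$. With positive probability, all $q_z$ in $V_r$ are within $t$ of $w$, and the same is true for $w'$. The values of $F_{V_r}$ on these two events differ by a quantity of order $r^2$. Theorem \ref{thm:src}(ii) gives $\sigma>0$.

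\subsection{Spin systems}

For every $\beta\in(0,\infty]$, deleting the term $H_z$ changes the free energy by at most $m_z$. The free energy is also additive over groups of terms that involve disjoint sets of spins. Let $\Gamma$ be the set of sites of $A\setminus B$ within $\ell^\infty$-distance $2r_0$ of $B$. Then $|\Gamma|\le Cr$ and
\[
|F_A-F_B-F_{A\setminus(B\cup\Gamma)}|\le\sum_{z\in\Gamma}m_z\le Cr+\Big|\sum_{z\in\Gamma}(m_z-\E m_z)\Big|.
\]
The last term depends only on $\omega_{A\setminus B}$, and its second moment is at most $Cr$. Together with $|F_{\{z\}}|\le m_z$, this proves (N1).

Next, let $F_L$ be the free energy of $\sum_{z\in V_L}H_z$ when the spins outside $V_L$ are fixed, or are determined by periodicity. Given $B\subset V_L$, keep the terms with $z+[-r_0,r_0]^2\subset B$, and the terms with $z\notin B$ that involve no spin of $B$. The other terms are indexed by a set $\Gamma'$ with $|\Gamma'|\le Cr$. Deleting them from $F_L$ and from $F_B$, we find
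\[
|F_L-F_B-F'|\le2\sum_{z\in\Gamma'}m_z,
\]
where $F'$ does not depend on $\omega_B$. Centering the $m_z$ as before gives (N2). So Theorem \ref{thm:src} applies to $F_L$, with the same $\sigma$.

For Gaussian couplings, $F_{\{z\}}$ is essentially unbounded, and hence $\sigma>0$. This completes the proof of Theorem \ref{thm:models}.\qed

\section{Applications to the traveling salesman and Steiner problems}
\label{sec:tsp}

\subsection{The cutting inequality}

The following deterministic fact is classical; the argument goes back to Karp \cite{Karp}.

\begin{lemma}
\label{lem:karp}
Let $\Xc$ be a finite set and let $B\subset\R^2$ be a square of side $r$. Put $\Xc_1=\Xc\cap B$ and $\Xc_2=\Xc\setminus B$. Let $d_B=\dist(B,\Xc_2)$, with $d_B=0$ if $\Xc_2$ is empty. Then
\[
|T(\Xc)-T(\Xc_1)-T(\Xc_2)|\le16r+2d_B.
\]
\end{lemma}

\begin{proof}
We may assume that both sets are nonempty. Joining the two optimal solutions by a segment, traversed twice in the case of tours, gives $T(\Xc)\le T(\Xc_1)+T(\Xc_2)+2(\sqrt2r+d_B)$.

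For the reverse inequality, observe that an optimal tour of $\Xc$ meets $\partial B$. Cut it into inner and outer arcs with endpoints on $\partial B$. The inner arcs and $\partial B$ form a connected multigraph that contains $\Xc_1$, and all its vertices of odd degree lie on $\partial B$. Joining them in consecutive pairs along $\partial B$ adds a length of at most $4r$ and makes the graph Eulerian. Hence $T(\Xc_1)$ is at most the length of the inner arcs plus $8r$. The same argument applies to the outer arcs, so $T(\Xc_1)+T(\Xc_2)\le T(\Xc)+16r$. For the Steiner tree, it suffices to add $\partial B$ to the inner part and to the outer part.
\end{proof}

Consider a Poisson process whose intensity takes values in a fixed interval $[p_1,p_2]\subset(0,\infty)$. Let $\Xc_A$ be its set of points in $A$, and let $\omega_z=\Xc_{\{z\}}-z$. For $\theta\in\R$, define
\begin{equation}
\label{eq:Ftheta}
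F_A=T(\Xc_A)+\theta\,\#\Xc_A.
\end{equation}
These cell problems satisfy (N1), with $K$ depending only on $p_1,p_2,\theta$. To see this, apply Lemma \ref{lem:karp} to $\Xc_A$, and note that the number of points is exactly additive. The variable $d_B$ depends only on $\omega_{A\setminus B}$. If $A$ contains no point at distance more than $t$ from $B$, then $d_B\le t$. Otherwise, following a path of cells from $B$ to such a point, we find at least $t/C-C$ cells of $A\setminus B$ that lie within distance $t$ of $B$. They are all empty when $d_B>t$. Thus $\Pb(d_B>t)\le Ce^{-t/C}$, and $\E d_B^2\le C$. Finally, for a square $B$ of side $\delta$,
\begin{equation}
\label{eq:crude}
|F_B|\le(\sqrt2\,\delta+|\theta|)\,\#\Xc_B.
\end{equation}
This bounds $\Var\,F_{\{z\}}$, and it also gives the uniform integrability required in Theorem \ref{thm:main}(ii).

\subsection{Proof of Theorem \ref{thm:tsp}}

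{\em Constant intensity.} For a constant intensity $p$, Theorem \ref{thm:src} applies to \eqref{eq:Ftheta}. Denote the resulting constants by $\sigma_\delta(p,\theta)$ and $\sigma(p,\theta)$. We claim that
\begin{equation}
\label{eq:pos}
\sigma(p,\theta)>0\qquad\text{for all }p>0\text{ and }\theta\in\R.
\end{equation}
Indeed, with positive probability a cell contains exactly $k^2$ points, so close together that $T\le1$. With positive probability it contains exactly $k^2$ points at mutual distances at least $1/(2k)$, and then $T\ge k/C$ for $k\ge2$. Since $k$ is arbitrary, the essential oscillation of $F_{V_1}$ is infinite, and Theorem \ref{thm:src}(ii) gives \eqref{eq:pos}.

\medskip
{\em A Poisson number of points.} Let $N$ be a Poisson variable with mean $n$, independent of the $X_i$. In this step and the next, $n$ need not be an integer. Put $L=\lceil\sqrt n\,\rceil$. The points $LX_1,\dots,LX_N$ form a Poisson process on $V_L$ with intensity $nL^{-2}f(x/L)$, and
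\[
L^{-1}\hF_{V_L}=T_N-\E T_N+\theta\,(N-n)/L.
\]
By Theorem \ref{thm:main}(ii), this variable is asymptotically Gaussian.

We compute its variance. Two Poisson processes on a square of side $\delta$, whose intensities differ by at most $t$, can be coupled so as to agree with probability at least $1-t\delta^2$. By \eqref{eq:crude}, $\Var\,F_B$ is thus a continuous function of the intensity, in the uniform norm. Since $f$ is uniformly continuous and $nL^{-2}\to1$,
\[
L^{-2}\sum_{B\in\Pc_\delta}\Var\,F_B\longrightarrow\int_{[0,1]^2}\sigma_\delta^2(f(x),\theta)\,dx.
\]
By Theorem \ref{thm:src}(i), $\sigma_\delta(p,\theta)\to\sigma(p,\theta)$ uniformly for $p$ in the range of $f$. Using \eqref{eq:xi} and letting $\delta\to\infty$, we conclude that
\begin{equation}
\label{eq:poisson}
T_N-\E T_N+\theta\,\frac{N-n}{\sqrt n}\xrightarrow[n\to\infty]{\Wc}\Nc\Big(0,\int_{[0,1]^2}\sigma^2(f(x),\theta)\,dx\Big).
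\end{equation}

\medskip
{\em Identification of the covariance.} Take $f\equiv1$ in \eqref{eq:poisson}. We see that $\Var\,T_N$ and $n^{-1/2}\Cov(T_N,N)$ have limits, which we call $\sigma^2$ and $\mu/2$. Since $\frac d{dn}\E T_N=n^{-1}\Cov(T_N,N)$, we have $\E T_N\sim\mu\sqrt n$. A process of intensity $p$ on a square of side $\delta$ is a dilation of a process of intensity $p\delta^2$ on the unit square. Therefore
\[
\sigma^2(p,\theta)=\sigma^2+\mu\theta\sqrt p+\theta^2p.
\]
With $p=1$ and $\theta=-\mu/2$, \eqref{eq:pos} gives $\sigma^2>\mu^2/4$. Since $\int\sqrt f\le1$, it follows that $\tau_f^2>0$.

For general $f$, \eqref{eq:poisson} and the Cram\'er--Wold device now show that the pair $\big(T_N-\E T_N,(N-n)/\sqrt n\big)$ converges in distribution, with its second moments, to a centered Gaussian pair $(\xi,\zeta)$ such that
\[
\Var\,\xi=\sigma^2,\qquad\Cov(\xi,\zeta)=\frac\mu2\int\sqrt f,\qquad\Var\,\zeta=1.
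\]

\medskip
{\em A fixed number of points.} We have $0\le T_{k+1}-T_k\le2\,\dist(X_{k+1},\{X_1,\dots,X_k\})$. Since $f$ is bounded below, this gives
\begin{equation}
\label{eq:addone}
\|T_{k+1}-T_k\|_2\le C/\sqrt k,\qquad k\ge1.
\end{equation}
For $t>0$, let $\Omega_t=\{n\le N\le n+t\sqrt n\}$. Conditionally on $\Omega_t$, the variable $T_n$ keeps its law, and \eqref{eq:addone} shows that $\E[(T_N-T_n)^2\,|\,\Omega_t]\le Ct^2$.

The probability of $\Omega_t$ has a positive limit, and the squares of $T_N-\E T_N$ are uniformly integrable. So the conditional law of $T_N-\E T_N$ given $\Omega_t$ converges in $\Wc$ to the law $\nu_t$ of $\xi$ given $0\le\zeta\le t$. Hence
\[
\limsup_{n\to\infty}\Wc(T_n-\E T_N,\nu_t)\le Ct.
\]
As $t\to0$, $\nu_t$ converges in $\Wc$ to the law of $\xi$ given $\zeta=0$, which is $\Nc(0,\tau_f^2)$. Thus $T_n-\E T_N$ converges in $\Wc$ to this law. In particular $\E T_n-\E T_N\to0$. This allows us to center at $\E T_n$, and it identifies $\mu$ as stated.\qed

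\section{An example that fails the corrector test in higher dimensions}
\label{sec:sharp}

In dimension $d$, the natural form of (N1) and (N2) has $Kr^{d-1}$ in place of $Kr$. One construction shows that Theorem \ref{thm:main} does not extend to $d\ge3$, and that its rate is optimal for $d=2$. In this construction, all the cell problems are identically zero.

\begin{proposition}
\label{prop:sharp}
Let $d\ge2$ and $L=2^m$, and let $\omega_z$, $z\in\{0,\dots,L-1\}^d$, be independent uniform signs. There are functions $F_L$ that change by at most $4^dr^{d-1}$ when $\omega$ is changed in a cube of side $r$, and a constant $c>0$, such that the following holds for large $L$.

{\upshape (i)} If $d=2$, then $\Var\,F_L\ge cL^2\vt(L)$.

{\upshape (ii)} If $d\ge3$, then $\Var\,F_L\ge cL^d$, and $L^{-d/2}\hF_L$ is at $\Wc$-distance at least $c$ from every Gaussian law.
\end{proposition}

\begin{proof}
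Let $0<t\le1$ and $G_{\{z\}}=t\omega_z$. For a dyadic cube $B$ of side $r\ge2$, let $S_B$ be the sum of $G_{B'}$ over its $2^d$ children $B'$, and let $G_B$ be the point of $[-r^{d-1},r^{d-1}]$ closest to $S_B$. Put $F_L=|G_V|$, where $V$ is the whole cube.

All these operations are $1$-Lipschitz in each argument. So a change of $\omega$ in a dyadic cube of side $r$ changes $F_L$ by at most $2r^{d-1}$. Any cube of side $r$ is covered by $2^d$ dyadic cubes of side less than $2r$, which gives the stated bound.

The variables $G_B$ are symmetric, and truncation decreases $\E\cosh(s\,\cdot)$. By induction, $\E e^{sS_B}\le e^{s^2v/2}$ with $v=t^2r^d$. Hence $\Pb(|S_B|>y)\le2e^{-y^2/(2v)}$, and integrating this bound gives
\[
\E(S_B-G_B)^2\le4t^2r^d\exp\big(-r^{d-2}/(2t^2)\big).
\]
The difference $t\sum_z\omega_z-G_V$ is the sum of all the errors $S_B-G_B$. At each scale these are independent and centered. Therefore
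\begin{equation}
\label{eq:example}
\Big\|\frac{F_L}{tL^{d/2}}-\frac{|\sum_z\omega_z|}{L^{d/2}}\Big\|_2\le2\sum_{j=1}^m\exp\Big(-\frac{2^{j(d-2)}}{4t^2}\Big).
\end{equation}
The second variable on the left converges in $\Wc$ to the absolute value of a standard normal variable.

If $d=2$, choose $t^2=1/(8\log m)$. The right side of \eqref{eq:example} is then $2/m$, so $\Var\,F_L\sim(1-2/\pi)t^2L^2$, which proves (i). If $d\ge3$, the right side tends to zero with $t$, uniformly in $m$. A small fixed $t$ then gives (ii).
\end{proof}

Item (i) shows that \eqref{eq:main} is attained up to a constant when $\delta=L$. The absolute value in the construction imitates a choice between two competing phases. Such phases do coexist in the three-dimensional random field Ising model \cite{BK}.

\section{Conclusions and open problems}
\label{sec:concl}

In two dimensions, the cutting inequality that yields the law of large numbers also determines the fluctuations. They are Gaussian, and they are reproduced on each realization by independent computations on patches that cover the domain. The rules of \cite{BJ} on sparse sampling hold in the same generality, for both SRC and the LRC model (L1). Stationarity is needed in the SRC case only to make the variance converge.

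The method has limits. It applies to quantities such as energies and counting functions, and it reaches the solutions only through the averages described in section \ref{sec:appl}. We have not applied it to the equation $-\nabla\cdot a(x/\eps)\nabla u=f$ with a macroscopic load. There the exterior of a square can change the mean gradient inside it, so \eqref{eq:cut} fails; that equation is the subject of \cite{AKM,DGO,GM}. We have not treated the minimal Euclidean matching either, because the parity of the number of points in a square may be felt far away.

Two questions seem the most natural. The doubly logarithmic rate cannot be improved in general, but it may be far from the truth for a particular problem such as the traveling salesman. And for $d\ge3$, Proposition \ref{prop:sharp} shows that a central limit theorem for tours or spin glasses needs some input beyond the size of the boundary effects.

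\appendix
\section{A lemma on sums of symmetric variables}

The following lemma says that a sum of many small independent terms cannot be nearly bounded unless its variance is small. The grouping argument is the one used for lower tail bounds in \cite{MS}.

\begin{lemma}
\label{lem:sym}
Let $Z_i$ be finitely many independent symmetric random variables with $|Z_i|\le b$, and let $S=\sum_iZ_i$. For every $M>0$ and every integer $n\ge1$,
\[
\E S^2\le2nb^2+\frac{32M^2}n+32\cdot11^n\,\E(|S|-M)_+^2.
\]
\end{lemma}

\begin{proof}
It suffices to prove the inequality conditionally on the $|Z_i|$. We may thus assume that these are deterministic and that the signs are independent and uniform. Let $s^2=\sum_iZ_i^2=\E S^2$. There is nothing to prove unless $s^2>2nb^2$ and $s^2>32M^2/n$.

Form groups of indices one after the other, and close a group as soon as its sum of squares reaches $s^2/(2n)$. This sum is then less than $s^2/(2n)+b^2<s^2/n$. After $n-1$ groups, put all the remaining indices in a last group. We obtain $S=S_1+\dots+S_n$, with independent symmetric terms such that $\E S_j^2\ge s^2/(2n)$ and $\E S_j^4\le3(\E S_j^2)^2$.

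The Paley--Zygmund inequality gives $\Pb(S_j^2\ge\frac14\E S_j^2)\ge3/16$. By symmetry,
\[
\Pb\big(S_j\ge s/\sqrt{8n}\big)\ge\frac3{32}>\frac1{11}.
\]
So with probability at least $11^{-n}$ we have $S\ge s\sqrt{n/8}>2M$. On this event, $S-M\ge S/2\ge s/\sqrt{32}$. Hence $\E(|S|-M)_+^2\ge11^{-n}s^2/32$.
\end{proof}

\end{document}
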